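# Sharp growth thresholds for the pointwise ergodic theorem and for Khinchin sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p\le\infty$ and $\eta>0$. We prove that the pointwise ergodic theorem in $L^p$ holds along some sequence with $a_{n+1}/a_n\ge 1+(\log n)^{-\eta}$ if and only if $\eta>1$ and $p\ge 1+1/\eta$. The same condition governs Khinchin sequences and Bourgain's random sequences. This closes the gap left by Jones, Lacey and Wierdl and solves two problems of Mondal, Roy and Wierdl. We also find the exact threshold for a range of Orlicz classes, including $L\log L$ and $L\log\log L$. Finally, we show that the $L^1$ theorem fails along $\lfloor\exp((\log n)^c)\rfloor$ for every $c>1$, which answers a question of Daskalakis, Mirek and Wierdl.

## 1. Introduction

We consider two kinds of averages.

- **(E)** $A_Nf(x)=\frac1N\sum_{n\le N}f(T^{a_n}x)$, where the $a_n$ are positive integers and $T$ preserves a probability measure $\mu$.
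- **(K)** $A_Nf(x)=\frac1N\sum_{n\le N}f(\lambda_nx)$ on $\mathbb R/\mathbb Z$ with Lebesgue measure $\mu$, where the $\lambda_n\ge2$ are distinct integers. Here we put $a_n=\log\lambda_n$.

A *gauge* is a continuous nondecreasing function $\psi:[0,\infty)\to[1,\infty)$ with $\psi(2t)\lesssim\psi(t)$. The class $L\psi(L)$ consists of the $f$ with $\int|f|\psi(|f|)\,d\mu<\infty$. The gauge $\max(1,t^{p-1})$ gives $L^p$.

In (E), the sequence is *good* for a class if $A_Nf$ converges a.e. for every system and every $f$ in the class. In (K), it is *Khinchin* for the class if $A_Nf\to\int f$ a.e. for every such $f$.

We call a sequence *bad* for a class if some $f\ge0$ in the class has $\limsup A_Nf=\infty$ a.e. It is *strong sweeping out* if there are sets $S$ of arbitrarily small measure with $\limsup A_N1_S=1$ and $\liminf A_N1_S=0$ a.e. In (E), these two properties are required in every aperiodic system on a standard atomless probability space.

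Fan, Fan and Li [12] reduce the $L^p$-Khinchin property, for $p<\infty$, to a maximal inequality for translations. They recall that $(2^{n^2})$ is $L^p$-Khinchin for $p>1$, while $(2^{2^n})$ is not even $L^\infty$-Khinchin. We ask where the boundary lies: how fast can a good sequence, or a Khinchin sequence, grow?

Size alone is no obstruction, because good sequences can consist of long blocks separated by huge gaps [5]. The classical hypothesis is therefore
$$
\frac{a_{n+1}}{a_n}\ge1+\frac1{w(n)}\quad\text{for all large }n, \tag{$R_w$}
$$
where $w:\mathbb N\to[2,\infty)$ is nondecreasing. Formulas for $w$ are meant for large $n$. In (K) the condition reads $\lambda_{n+1}\ge\lambda_n^{1+1/w(n)}$.

Given nonincreasing $\sigma_m\in(0,1]$ with $W(M)=\sum_{m\le M}\sigma_m\to\infty$, the *random sequence* is obtained by selecting each $m$ independently with probability $\sigma_m$.

### Previous results

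- Lacunary sequences are not $L^p$-good for $p<\infty$ (Bellow [4]), and are strong sweeping out [1].
- Jones and Wierdl [15] proved that $(R_w)$ with $w=(\log n)^\eta$ prevents $L^p$-goodness if $\eta<1/p$. Jones, Lacey and Wierdl [14] constructed $L^2$-good examples for $\eta>1$.
- Bourgain [7] proved that for $1<p\le2$ the random sequence with $\sigma_m=(\log\log m)^\eta/m$ is a.s. $L^p$-good if $\eta>1/(p-1)$.
- For bounded functions the gap was exponential. Mondal, Roy and Wierdl [17] proved strong sweeping out for $w=(\log\log n)^{1-\varepsilon}$, with a slight refinement. They asked whether $w=\log\log n$ forces strong sweeping out, and whether $w=\log n$ forces divergence in $L^2$.
- Christ [9] constructed $L^1$-good sequences with $a_n\asymp n^m$ for every integer $m\ge2$. Random sequences with $\sigma_m=m^{-\alpha}$ are a.s. $L^1$-good for $\alpha<1/2$ [16] and for $\alpha=1/2$ [8].
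- Daskalakis, Mirek and Wierdl [10] proved that $\lfloor\exp((\log n)^c)\rfloor$ is $L^p$-good for $p>1$ and $1<c<8/7$. They asked whether the weak $(1,1)$ inequality, and with it the $L^1$ theorem, also holds.

### New results

**Theorem 1.** *Let $\eta>0$, $1<p\le\infty$ and $w(n)=(\log n)^\eta$. The following are equivalent.*

1. *Some $L^p$-good sequence satisfies $(R_w)$.*
2. *Some $L^p$-Khinchin sequence satisfies $(R_w)$.*
3. *The random sequence with $\sigma_m=(\log\log m)^\eta/m$ for large $m$ is a.s. $L^p$-good.*
4. *$\eta>1$ and $p\ge1+1/\eta$.*

*If $\eta\le1$, then every sequence satisfying $(R_w)$, and almost surely the random sequence, is strong sweeping out.*

Thus both questions of [17] have affirmative answers, and Bourgain's exponent is optimal. The endpoint $\eta=1/(p-1)$ is attained for $1<p<2$ but not for $p=2$.

**Theorem 2.** *The following sequences are $L^1$-bad:*

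(a) *any sequence, in either setting, with $\frac n{\log n}\big(\frac{a_{n+1}}{a_n}-1\big)\to\infty$;*

(b) *almost surely, the random sequence, whenever $\liminf_{M\to\infty} \log W(M)/\log M=0$;*

(c) *$a_n=\lfloor\exp((\log n)^c)\rfloor$, for every $c>1$.*

Part (c) answers the question of [10] in the negative.

**Theorem 3.** *Let $\psi$ be a gauge with $\psi(t^2)\lesssim\psi(t)$ and $\psi(t)\gtrsim\log\log t$ for large $t$. There is an $L\psi(L)$-good sequence satisfying $(R_w)$ if and only if, for some $C$,*
$$
\log\frac n{w(n)}\le C\,\psi(w(n))\quad\text{for all large }n. \tag{1}
$$
*The same holds for Khinchin sequences.*

For $L\log L$ the condition is $w(n)\ge n^\varepsilon$ for some $\varepsilon>0$. For $L\log\log L$ it is $w(n)\ge n/(\log n)^C$ for some $C$.

The obstructions under $(R_w)$ all come from the next theorem. Put
$$g(n)=\lceil3w(n)\log w(n)\rceil .$$

**Theorem 4.** *Assume $(R_w)$, in either setting.*

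(a) *If $\sum_n\frac1{n\,g(n)}=\infty$, the sequence is strong sweeping out.*

(b) *If $\psi$ is a gauge and $\limsup_n\frac{\log(n/g(n))}{\psi(g(n))}=\infty$, the sequence is bad for $L\psi(L)$.*

Some borderline cases are not decided here. One is $w=\log n\log\log n$ for $p\ge2$. Another is $L^1$ for arbitrary sequences with $n/\log n\lesssim w(n)=o(n)$.

**Method.** The counterexamples in [15, 17] come from rotations. Ours are sets of sums of many distinct terms of the sequence, with a prescribed number of terms from each block of indices. If the summands can be recovered from the sum, these numbers act as independent coordinates, and averaging over one block changes just one of them. Adjacent layers differ in size by a factor of only about $g$. This slow growth of iterated sumsets is the familiar obstruction to expansion in abelian Cayley graphs.

## 2. From finite configurations to divergence

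This section adapts standard arguments: the tower transference used in [12], Sawyer's random translates [19], and the category argument of [11].

Let $G=\mathbb Z$ in (E) and $G=\log\mathbb Q_{>0}$ in (K). For a function $\varphi$ on $G$, put $A_N\varphi(z)=\frac1N\sum_{n\le N}\varphi(z+a_n)$. In (E), fix an aperiodic system.

We use the Rokhlin lemma of Avila and Candela [2]. Let $(T^v)$ be a free measure-preserving action of $\mathbb N_0^d$ on a standard atomless probability space. Then for every $H$ there is a set $X_0$ such that the sets $X_v=(T^v)^{-1}X_0$, $v\in\{0,\dots,H-1\}^d$, are disjoint and have total measure as close to $1$ as we wish.

**Lemma 5.** *Let $\Phi\ge0$ with $\Phi(0)=0$. Let $\varphi\ge0$ be finitely supported on $G$, and let $B\subset G$ be finite and nonempty. Suppose that each $z\in B$ has $A_N\varphi(z)\ge\theta$ for some $N$. Then for $0<\delta<1$ there is a measurable $f$ with values in $\varphi(G)$ such that*
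$$
\mu\{\sup_NA_Nf\ge\theta\}\ge1-\delta,\qquad
\int\Phi(f)\,d\mu\le\frac{3\log(6/\delta)}{|B|}\sum_{z\in G}\Phi(\varphi(z)).
$$

*Proof.* Only finitely many $a_n$ are involved. All the data lie in a subgroup $\mathbb Z^d$, generated by $1$ in (E) and by the logarithms of finitely many primes in (K). The relevant $a_n$ lie in $\mathbb N_0^d$, which acts freely.

Form $Z\subset\mathbb Z^d$ by selecting points independently with probability
$$q=1-(\delta/6)^{1/|B|}\le\log(6/\delta)/|B|.$$
Put $\varphi^*(y)=\max_{z\in Z}\varphi(y-z)$. Then $\mathbb E\,\Phi(\varphi^*(y))\le q\sum\Phi(\varphi)$. Also $y\in Z+B$ with probability $1-\delta/6$, and in that case $A_N\varphi^*(y)\ge\theta$ for one of the relevant $N$.

Choose a tower so that the levels $X_v$ with $v\ge a_n$ coordinatewise, for all relevant $n$, have total measure at least $1-\delta/6$. Put $f=\varphi^*(-v)$ on each $X_v$, and $f=0$ off the tower. On the levels just specified, $f(T^{a_n}x)=\varphi^*(-v+a_n)$.

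The expected measure of $\{\sup_N A_Nf<\theta\}$ is therefore at most $\delta/3$. The expectation of $\int\Phi(f)$ is at most $q\sum\Phi(\varphi)$. By Markov's inequality, some $Z$ gives both conclusions. ∎

**Lemma 6.**

(a) *Suppose that for every $\delta>0$ there is a set $S$ with $\mu(S)<\delta$ and $\mu\{\sup_NA_N1_S>1-\delta\}>1-\delta$. Then strong sweeping out holds in the system.*

(b) *Let $\psi$ be a gauge. Suppose there are pairs $(\varphi,B)$ as in Lemma 5, with $\theta=1$, for which $|B|/\sum\varphi\,\psi(\varphi)$ is arbitrarily large. Then the sequence is bad for $L\psi(L)$.*

*Proof.* (a) Work in the measure algebra, which is complete for the metric $\mu(S\triangle S')$. Let $\mathcal U_k$ consist of the $S$ with
$$\mu\{\sup_{N\ge k}A_N1_S>1-1/k\}>1-1/k.$$
This set is open, since membership is witnessed by finitely many $N$.

The first $k$ averages of $1_S$ vanish off a set of measure $k\mu(S)$. Hence the hypothesis gives members of $\mathcal U_k$ of arbitrarily small measure. Since $\mathcal U_k$ is closed under taking supersets, it is dense.

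By Baire's theorem, the sets $S$ for which both $S$ and its complement lie in every $\mathcal U_k$ are dense. These sets have $\limsup A_N1_S=1$ and $\liminf A_N1_S=0$ a.e.

(b) Let $\Phi(t)=t\psi(t)$. Lemma 5 and the doubling property give $f_k\ge0$ with $\int\Phi(kf_k)\le2^{-k}$ and $\mu\{\sup_NA_Nf_k\ge1\}\ge1-2^{-k}$. Then $f=\sup_kkf_k$ lies in $L\psi(L)$ and $\sup_NA_Nf=\infty$ a.e. Each $A_Nf$ is finite a.e., so $\limsup A_Nf=\infty$ a.e. ∎

## 3. The sumset construction

For a finite set $F$ of indices, write $s(F)=\sum_{n\in F}a_n$.

**Definition.** Let $N_i,k_i$ $(1\le i\le J)$ be positive integers. A *frame of density $\theta>0$* consists of disjoint sets $I_i\subset\{1,\dots,N_i\}$ and a nonempty family $\mathcal F$ of subsets of $\bigcup I_i$, closed under taking subsets, with the following properties.

- **(F1)** The map $s$ is injective on $\mathcal F$.
- **(F2)** Suppose $F\in\mathcal F$, $|F\cap I_l|\le k_l$ for all $l$, and $|F\cap I_i|<k_i$. Then $F\cup\{n\}\in\mathcal F$ for at least $\theta N_i$ elements $n\in I_i\setminus F$.

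**Lemma 7.** *Suppose that a frame of density $\theta$ exists.*

(a) *There are nonempty finite sets $E,B\subset G$ with $|B|\ge|E|\sum_ik_i/N_i$ and $\max_iA_{N_i}1_E\ge\theta$ on $B$.*

(b) *If $N_i/k_i=t$ for all $i$, there are nonempty finite sets $E,B\subset G$ with $|B|\ge\theta Jt|E|$ and $\max_iA_{N_i}(t1_E)\ge1$ on $B$.*

*Proof.* For an integer vector $0\le\mathbf m\le\mathbf k$, let $E(\mathbf m)$ be the set of sums $s(F)$ with $F\in\mathcal F$ and $|F\cap I_i|=m_i$ for all $i$. These sets are nonempty by (F2) and pairwise disjoint by (F1).

Suppose $m_i<k_i$, and count pairs $F\subset F'$ of types $\mathbf m$ and $\mathbf m+e_i$. This gives
$$
\theta N_i|E(\mathbf m)|\le(m_i+1)|E(\mathbf m+e_i)|\le N_i|E(\mathbf m)|. \tag{2}
$$

(a) Take $E=E(\mathbf k)$ and $B_i=E(\mathbf k-e_i)$. By (F2), $A_{N_i}1_E\ge\theta$ on $B_i$. By (2), $|B_i|\ge|E|k_i/N_i$. Let $B$ be the disjoint union of the $B_i$.

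(b) Put $\mathbf m=(k_1-1,\dots,k_J-1)$, $E=-E(\mathbf m)$ and $B_i=-E(\mathbf m+e_i)$. If $z=-s(F)\in B_i$, then $z+a_n\in E$ for each of the $k_i$ elements $n\in F\cap I_i$. So $A_{N_i}1_E\ge1/t$ on $B_i$. By (2), $|B_i|\ge\theta t|E|$. Again let $B=\bigcup B_i$. ∎

**Lemma 8.** *Suppose the inequality in $(R_w)$ holds for $n\ge n_0$. Let $Q\ge4$ and $N_1,\dots,N_J$ be powers of $2$ with $N_1\ge Qn_0$ and $N_{i+1}\ge2QN_i$. If $1\le k_i\le N_i/(2Qg(N_i))$ for all $i$, then there is a frame of density $1-2/Q$.*

*Proof.* Call a finite set $F$ of integers $\ge n_0$ *spread* if $n-m\ge g(n)$ for all $m<n$ in $F$. As for Zeckendorf expansions, we claim that a spread set with largest element $n$ has
$$s(F)<a_{n+1}.$$
This is clear for singletons. Otherwise let $m$ be the second largest element, and write $w=w(n)$. We have $g(n)-1\ge2w\log w$ and $\log(1+1/w)\ge1/(2w)$. By induction,
$$
s(F\setminus\{n\})<a_{m+1}\le a_n(1+1/w)^{-(g(n)-1)}\le a_n/w .
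$$
Thus $s(F)<a_n(1+1/w)\le a_{n+1}$, as claimed.

Distinct spread sets therefore have distinct sums. Indeed, remove their common elements and let $n$ be the largest remaining element. One of the two remaining sums is at least $a_n$, and the other is less than $a_n$.

Let $I_i=(N_i/Q,N_i]\cap\mathbb Z$, and let $\mathcal F$ consist of the spread subsets of $\bigcup I_i$. The distance from $I_i$ to all earlier blocks exceeds $N_i/(2Q)\ge g(N_i)$. So $n\in I_i$ can be added to $F\in\mathcal F$ whenever its distance from $F\cap I_i$ is at least $g(N_i)$. If $|F\cap I_i|<k_i$, this excludes at most $2k_ig(N_i)\le N_i/Q$ elements of $I_i$. This proves (F2). ∎

**Proof of Theorem 4.** (a) Fix $Q=2^b\ge4$ and put $k(N)=\lfloor N/(2Qg(N))\rfloor$. By Cauchy condensation, $\sum_j1/g(2^j)=\infty$. Hence $\sum_jk(2^j)/2^j=\infty$, and this series diverges along some residue class of $j$ modulo $b+1$.

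Take the $N_i$ to be finitely many large powers $2^j$ from this class with $k(2^j)\ge1$, and put $k_i=k(N_i)$. Lemmas 8 and 7(a) give $E,B$ with $|B|/|E|$ arbitrarily large and $\max_iA_{N_i}1_E\ge1-2/Q$ on $B$. Since $Q$ is arbitrary, Lemma 5 with $\Phi(t)=t$ and Lemma 6(a) finish the proof.

(b) Take $Q=4$. Given $n$, let $t$ be the power of $2$ with $8g(n)\le t<16g(n)$. Let the $N_i$ be the numbers $8^jt$, $j\ge0$, lying in $[4n_0,n]$, and put $k_i=N_i/t$. Their number is $J\ge\log_8(n/g(n))-O(1)$.

Lemmas 8 and 7(b) give $\varphi=t1_E$ and $B$ with
$$
\frac{|B|}{\sum\varphi\,\psi(\varphi)}\ge\frac J{2\psi(t)}\gtrsim\frac{J}{\psi(g(n))}.
$$
This is unbounded in $n$, so Lemma 6(b) applies. ∎

**Proof of Theorem 2(a).** The hypothesis gives $(R_w)$ for a nondecreasing $w=o(n/\log n)$. Then $g(n)=o(n)$, and Theorem 4(b) applies with $\psi=1$. ∎

## 4. Matching convergence theorems

We combine Bourgain's random method [7] with a three-way truncation of $f$. The largest values are handled by counting supports, as in [9, 16]. Write $\Pi f$ for the conditional expectation onto the $T$-invariant sets.

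**Proposition 9.** *Let $S_1\subset S_2\subset\cdots\subset\mathbb N$ satisfy $|S_N|\lesssim N$, and put $K_Nf=\frac1N\sum_{m\in S_N}f\circ T^m$. Let $\bar K_N$ be positive operators, uniformly bounded on $L^1$. Let $\psi$ be a gauge and $0<v(N)\le N$. Assume, with $t$ ranging over $[1,\infty)$:*

1. *$\bar K_Nf\to\Pi f$ a.e. for every $f\in L^1$;*
2. *$\|K_N-\bar K_N\|_{L^2\to L^2}^2\lesssim1/v(N)$;*
3. *$v(N)\le2t$ implies $\log(N/t)\le C\psi(t)$;*
4. *$\sum_{i\ge0}2^{-i}\psi(2^it)\lesssim\psi(t)$.*

*Then $K_Nf\to\Pi f$ a.e. for every $f\in L\psi(L)$.*

*Proof.* By linearity we may assume $f\ge1$. Fix $\tau>1$ and, until the last step, restrict $N$ to the set $\{\lfloor\tau^j\rfloor:j\ge0\}$. By assumption 3,
$$\#\{N\ge t:v(N)\le2t\}\lesssim\psi(t).$$
Apply this with $2^it$ in place of $t$, and use $v(N)\le N$ and assumption 4. We get
$$
\sum_{N:\,v(N)\ge t}\frac1{v(N)}\lesssim\sum_{i\ge0}\frac{\psi(2^it)}{2^it}\lesssim\frac{\psi(t)}t .
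$$

Let $f_N^1,f_N^2,f_N^3$ be the restrictions of $f$ to $\{f\le v(N)\}$, $\{v(N)<f\le N\}$ and $\{f>N\}$. Then
$$
\sum_N\|(K_N-\bar K_N)f_N^1\|_2^2\lesssim\int f^2\sum_{N:\,v(N)\ge f}\frac1{v(N)}\lesssim\int f\psi(f),
$$
$$
\sum_N\|(K_N-\bar K_N)f_N^2\|_1\lesssim\int f\cdot\#\{N:v(N)<f\le N\}\lesssim\int f\psi(f),
$$
$$
\sum_N\mu\{K_Nf_N^3\ne0\}\lesssim\sum_NN\mu\{f>N\}\lesssim\int f .
$$
Moreover $\limsup\bar K_Nf_N^3\le\Pi(f1_{f>R})$ a.e. for every $R$, so $\bar K_Nf_N^3\to0$ a.e. Hence $K_Nf\to\Pi f$ a.e. along the restricted $N$.

Since $NK_Nf$ is nondecreasing in $N$, the full sequence has all its limit points between $\tau^{-1}\Pi f$ and $\tau\Pi f$. Let $\tau\downarrow1$. ∎

To verify assumption 2 we use a standard estimate. Let $P_N$ be a random polynomial of degree at most $M_N$, with coefficients bounded by $1$, where $M_N\ge N$ and $\log M_N\lesssim N$. Suppose that for each $|\zeta|=1$, the value $P_N(\zeta)$ is a sum of independent centred variables bounded by $2$, with total variance $O(N)$. Then almost surely, for large $N$,
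$$
\sup_{|\zeta|=1}|P_N(\zeta)|^2\lesssim N\log M_N. \tag{3}
$$
Indeed, by Bernstein's inequality the bound fails at a given point with probability at most $M_N^{-6}$, if the constant is large. Apply this at $M_N^3$ equally spaced points, and use $|P_N'|\le M_N^2$ and Borel–Cantelli. By von Neumann's inequality, (3) bounds the squared $L^2$ operator norm of $P_N(T)$ in all systems at once.

**Lemma 10.** *Suppose that for large $n$ we have $w(n)\le n$ and $w(n)/n$ is nonincreasing. Then there is an increasing sequence of positive integers satisfying $(R_w)$ with the following property. In every system there are positive $L^1$-contractions $\bar K_N$ satisfying assumption 1 and*
$$
\|A_N-\bar K_N\|_{L^2\to L^2}^2\lesssim\frac1N\sum_{n\le N}\frac1{w(n)}. \tag{4}
$$

*Proof.* For a large $n_1$, replace $w(n)$ by $\min(2n,w(n_1))$ when $n<n_1$. Now $2\le w(n)\le2n$ and $w(n)/n$ is nonincreasing for all $n$. Define
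$$b_1=2,\qquad l_n=\lceil2b_n/w(n)\rceil,\qquad b_{n+1}=b_n+2l_n.$$
The numbers $q_n=b_n/w(n)$ satisfy $q_1=1$ and
$$\frac{q_{n+1}}{q_n}\ge\Big(1+\frac4{w(n)}\Big)\frac n{n+1}\ge\frac{n+2}{n+1}.$$
Thus $l_n$ is nondecreasing and tends to infinity. Also $l_n\le3q_n$, so $\log b_{N+1}\lesssim\sum_{n\le N}1/w(n)$.

Choose the $a_n$ independently and uniformly from the integers in $[b_n,b_n+l_n)$. Every choice satisfies $(R_w)$, because
$$a_{n+1}-a_n>l_n\ge(b_n+l_n)/w(n)>a_n/w(n).$$
Let $\bar K_N$ be the expectation of $A_N$. Then (3), with $M_N=b_{N+1}$, gives (4) almost surely.

The kernel of $\bar K_N$ is at most twice $\frac1N\sum_{n\le N}(2l_n)^{-1}1_{[b_n,b_{n+1})}$. This is a nonincreasing probability density on $\{2,3,\dots\}$, hence a convex combination of uniform densities on initial segments. The maximal ergodic theorem therefore shows that $\sup_N|\bar K_Nf|$ is of weak type $(1,1)$.

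Assumption 1 holds for invariant functions, and for coboundaries of bounded functions because $l_n\to\infty$. These span a dense subspace of $L^1$, so it holds on all of $L^1$. ∎

## 5. Proofs of Theorems 1 and 3

If $A_Nf\to\Pi f$ a.e. along $(a_n)$ for all $f$ in a class and all systems, then $\lambda_n=2^{a_n}$ is Khinchin for that class, because $x\mapsto2x$ is ergodic. This passage preserves $(R_w)$. So the existence assertions need only be proved in (E), with limit $\Pi f$.

**Theorem 1: convergence.** Let $\eta>1$. Take $\psi(t)=\max(1,t^{1/\eta})$ and $v(N)=\min(N,(\log3N)^\eta)$. Assumptions 3 and 4 of Proposition 9 hold, and the right side of (4) is $O(1/v(N))$. Hence the sequence of Lemma 10 is good for $L^{1+1/\eta}$, and so for every larger $p$.

For the random sequence, $W(M)\sim\log M\,(\log\log M)^\eta$. Let $M_N$ be least with $W(M_N)\ge N$, so that $\log M_N\asymp N/(\log N)^\eta$. Let $S_N$ be the set of selected integers up to $M_N$. Almost surely $|S_N|\sim N$. Put
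$$\bar K_Nf=\frac1N\sum_{m\le M_N}\sigma_m\,f\circ T^m.$$
Assumption 1 follows from Birkhoff's theorem by partial summation, and assumption 2 follows from (3). So $K_Nf\to\Pi f$ a.e. for $f\in L^{1+1/\eta}$. Since $|S_N|\sim N$, positivity gives the same for $A_Nf$.

**Theorem 1: divergence.** Suppose $(R_w)$ holds with $w=C(\log n)^\eta$, for any constant $C>0$. Then $g(n)\asymp(\log n)^\eta\log\log n$. Theorem 4(a) gives strong sweeping out if $\eta\le1$. Theorem 4(b) gives $L^p$-badness if $\eta(p-1)<1$.

For the random sequence, fix $\varepsilon>0$. Partition $\mathbb N$ into consecutive intervals $H_i$ such that $\sum_{m\in H_i}\sigma_m$ is at least $\varepsilon$ and tends to $\varepsilon$. Keep the least selected integer of $H_i$, if there is one, whenever $H_{i-1}$ contains no selected integer.

Apply the strong law separately to even and odd $i$. It shows that the kept integers $a'_n$ almost surely have relative density
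$$\beta_\varepsilon=e^{-\varepsilon}(1-e^{-\varepsilon})/\varepsilon$$
in the random sequence. In particular $\log\log a'_n\sim\log n$.

A whole interval $H_i$ lies between $a'_n$ and $a'_{n+1}$, so $\varepsilon\le(a'_{n+1}-a'_n)\sigma_{a'_n}$. Hence $(a'_n)$ satisfies $(R_w)$ with $w=C_\varepsilon(\log n)^\eta$.

For $f\ge0$, the upper limit of the averages along $(a_n)$ is at least $\beta_\varepsilon$ times the upper limit along $(a'_n)$. This transfers $L^p$-badness. Since $\beta_\varepsilon\to1$ as $\varepsilon\to0$, Lemma 6(a) also transfers strong sweeping out. ∎

**Theorem 3: necessity.** By Theorem 4(b), a good or Khinchin sequence has $\log(n/g(n))\le C\psi(g(n))$. The assumptions on $\psi$ give $\psi(g)\lesssim\psi(w)$ and $\log(g/w)\lesssim\psi(w)$. Hence (1) holds.

**Theorem 3: sufficiency.** Assume (1) with $C>0$, and define $w_*(n)$ by
$$w_*(n)\exp\big(C\psi(w_*(n))\big)=n.$$
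Then $w_*\le\min(w,n)$ for large $n$, the function $w_*$ increases to infinity, and $n/w_*(n)$ is nondecreasing. We may therefore replace $w$ by $\max(2,w_*)$ and use Lemma 10.

For $n\le N$ we have $1/w(n)\le N/(n\,w(N))$. Splitting the sum at $n=N/w(N)$ gives
$$\frac1N\sum_{n\le N}\frac1{w(n)}\lesssim\frac{\log w(N)}{w(N)}.$$
So assumption 2 holds with $v(N)=\min(N,w(N)/\log w(N))$.

If $N$ is large and $v(N)\le2t$, then $w(N)\le t':=C_1t\log(2t)$. Therefore
$$\log(N/t)\le\log(t'/t)+C\psi(t')\lesssim\psi(t),$$
which is assumption 3. Finally, $\psi(t^2)\lesssim\psi(t)$ implies $\psi(2^it)\lesssim(i+1)^{O(1)}\psi(t)$, which gives assumption 4. Proposition 9 applies. ∎

## 6. Failure in $L^1$ just beyond polynomial growth

The sequences in Theorem 2(b),(c) may grow too slowly for Lemma 8. We build frames for them from the scarcity of additive relations.

**Lemma 11.** *Suppose that for every $J$ there are arbitrarily large $N$ with the following property. There is a graph on the integers in $(N,2^JN]$, with at most $N^{7/4}$ edges, whose independent sets $F$ of size at most $2^{J+1}$ have distinct sums $s(F)$. Then the sequence is $L^1$-bad, and the weak $(1,1)$ maximal inequality fails on $G$.*

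*Proof.* Delete the at most $2N^{7/8}$ vertices of degree greater than $N^{7/8}$. For $1\le i\le J$, put $N_i=2^iN$ and $k_i=2^i$, and let $I_i$ be the set of remaining vertices in $(N_i/2,N_i]$. Let $\mathcal F$ consist of the independent subsets of $\bigcup I_i$ of size at most $2^{J+1}$.

Each member of $\mathcal F$ has $O_J(N^{7/8})$ neighbours, and $\sum k_i<2^{J+1}$. So for large $N$ this is a frame of density $1/4$. Lemma 7(b) gives $\varphi=N1_E$ and $B$ with $|B|\ge\frac J4\sum\varphi$. Now apply Lemma 6(b). ∎

**Proof of Theorem 2(b).** Fix $J$, and let $M\to\infty$ along a sequence on which $W(M)=M^{o(1)}$. Put $N=2\lceil W(M)\rceil$, and let $M'$ be least with $W(M')\ge2^{J+1}N$. By Chebyshev's inequality, with probability tending to $1$ we have $a_n\in(M,M']$ for all $N<n\le2^JN$.

Consider relations $\pm m_1\pm\dots\pm m_r=0$ among $r\le2^{J+2}$ distinct selected integers in $(M,M']$. The last integer is determined by the others and the signs. Since $\sigma_M\le W(M)/M$, the expected number of relations is at most
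$$\sum_r2^rW(M')^{r-1}\sigma_M=M^{-1+o(1)}.$$
So the graph with no edges works in Lemma 11 with probability tending to $1$. Almost surely it works for infinitely many $N$, for every $J$. ∎

It remains to prove Theorem 2(c). Put $h(x)=\exp((\log x)^c)$. For $c>2$, part (a) applies, since $a_{n+1}/a_n-1\sim c(\log n)^{c-1}/n$. **From now on, $1<c\le2$.**

Fix integers $R\ge2$ and $r\ge3$, and signs $\varepsilon_1,\dots,\varepsilon_r$. A *relation* is an $r$-tuple of distinct integers $n_i\in(N,RN]$ with
$$\Big|\sum_i\varepsilon_ih(n_i)\Big|\le r.$$
Its *pairs* are the sets $\{n_i,n_j\}$ with $i\ne j$ and $\varepsilon_i=\varepsilon_j$. Every relation has at least one pair.

**Proposition 12.** *For large $N$, any family of relations, no two of which share a pair, has at most $N^{3/2}$ members.*

**Proof of Theorem 2(c) from Proposition 12.** Take $R=2^J$. For each $3\le r\le2^{J+2}$ and each choice of signs, take a maximal family as in the proposition. Let the edges of a graph be all pairs of members of these families. There are $O_J(N^{3/2})$ edges, and by maximality every relation has a pair that is an edge.

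For distinct integers $n,n'\in(N,RN]$, the mean value theorem gives
$$|h(n)-h(n')|\ge h(N)/(RN). \tag{5}$$
Suppose $F\ne F'$ have size at most $2^{J+1}$ and $s(F)=s(F')$. By (5), $F\triangle F'$ has at least three elements when $N$ is large. It forms a relation, with opposite signs on $F\setminus F'$ and $F'\setminus F$. So $F$ or $F'$ contains an edge, and Lemma 11 applies. ∎

### 6.1. Two tools

The proof of Proposition 12 follows the familiar strategy of combining the determinant method with functional transcendence. We use two published theorems.

**Parametrization** (Pila and Wilkie [18, §5], with Wilkie's theorem [20] that $\mathbb R_{\exp}$ is o-minimal). Consider a family of subsets of $(0,1)^d$ of dimension at most $d-1$, definable in $\mathbb R_{\exp}$. For every $q$, each member is covered by a bounded number of images of $C^q$ maps $(0,1)^{d-1}\to(0,1)^d$ whose derivatives of order at most $q$ are bounded by $1$. The bound depends only on the family and on $q$.

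**Ax's theorem** [3, Theorem 3]. Let $\partial$ be a derivation of a field of characteristic zero, with field of constants $k$. Suppose that $\partial\alpha_l=\partial\beta_l/\beta_l$ for $1\le l\le m$, where $m\ge1$, and that the $\alpha_l$ are $\mathbb Q$-linearly independent modulo $k$. Then $k(\alpha_1,\beta_1,\dots,\alpha_m,\beta_m)$ has transcendence degree at least $m+1$ over $k$.

The next lemma is the Bombieri–Pila argument [6] for points near a set. Habegger [13] has more general results of this kind.

**Lemma 13.** *Fix a definable family as above, with $d\ge2$, and let $\varepsilon>0$. There is $D$ such that, for all large integers $M$, the points of $M^{-1}\mathbb Z^d$ within $M^{-4D}$ of any one member of the family lie on $O(M^\varepsilon)$ algebraic hypersurfaces of degree at most $D$.*

*Proof.* Put $m=\binom{D+d}d$ and $q=\lceil4dD/\varepsilon\rceil$, with $D$ so large that $m\ge2q^{d-1}$. Parametrize to order $q$, and cut each parameter domain into $O(M^\varepsilon)$ cubes of side at most $M^{-\varepsilon/d}$.

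On one cube, each of the $m$ monomials of degree at most $D$, composed with the parametrizing map, is within $O(M^{-4D})$ of its Taylor polynomial of degree less than $q$. These Taylor polynomials lie in a space of dimension at most $q^{d-1}\le m/2$.

Evaluate the monomials at any $m$ of the given points near the image of this cube. The resulting matrix has bounded entries and is within $O(M^{-4D})$ of a matrix of rank at most $m/2$. Its determinant is therefore $O(M^{-2Dm})$. The determinant also lies in $M^{-Dm}\mathbb Z$, so it vanishes for large $M$.

Hence one nonzero polynomial of degree at most $D$ vanishes at all the points associated with the cube. ∎

### 6.2. Proof of Proposition 12

Suppose that for infinitely many $N$ there is such a family $\Sigma_N$ with $|\Sigma_N|>N^{3/2}$. Fix a nonprincipal ultrafilter on these $N$. "For most $N$" refers to this ultrafilter.

A real sequence $(z_N)$ is *moderate* if, for some $A$, $|z_N|\le N^A$ for most $N$. It is *negligible* if, for every $A$, $|z_N|\le N^{-A}$ for most $N$. The moderate sequences modulo the negligible ones form a field $\mathbb K\supset\mathbb R$, Robinson's asymptotic field.

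**Step 1: a prime ideal.** Let $\mathcal R$ be the ring of Laurent polynomials over $\mathbb K$ in variables $X_i,\Lambda_i,U_i,Y_i$, for $1\le i\le r$. Given $P\in\mathcal R$, choose representatives of its coefficients and substitute
$$X_i=\xi_i,\quad\Lambda_i=\log\xi_i,\quad U_i=(\log\xi_i)^c,\quad Y_i=h(\xi_i)/h(N).$$
This gives smooth functions $P_N(\xi)$ on $\Omega_N=(N/2,2RN)^r$.

Because $c\le2$, the substituted quantities and their inverses are bounded by $N^{O(1)}$ on $\Omega_N$. So $P_N$ is bounded by $N^{O(1)}$, and changing representatives changes it by a uniformly negligible amount. Differentiation in $\xi_i$ corresponds to the following derivation of $\mathcal R$:
$$
D_i=\partial_{X_i}+X_i^{-1}\Big(\partial_{\Lambda_i}+c\,U_i\Lambda_i^{-1}\big(\partial_{U_i}+Y_i\partial_{Y_i}\big)\Big).
$$

Call a sequence $Z=(Z_N)$ of subsets $Z_N\subset\Sigma_N$ *large* if, for some $\delta>0$, $|Z_N|\ge N^{1+\delta}$ for most $N$. Let $I(Z)$ be the proper ideal of those $P$ for which $\max_{Z_N}|P_N|$ is negligible.

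Since $\mathcal R$ is Noetherian, we can choose a large $Z$ such that $\mathfrak p=I(Z)$ is maximal among these ideals. Then
$$I(Z')=\mathfrak p\quad\text{for every large }Z'\subset Z. \tag{6}$$
The ideal $\mathfrak p$ is prime. Indeed, if $PP'\in\mathfrak p$, split $Z_N$ according to whether $|P_N|\le|P_N'|$. One part is large, so (6) puts $P$ or $P'$ in $\mathfrak p$.

Let $\mathbb L$ be the fraction field of $\mathcal R/\mathfrak p$, and let $x_i,\ell_i,u_i,y_i\in\mathbb L^\times$ be the images of the variables. Since $c>1$, the sequence $1/h(N)$ is negligible. Together with (5), this gives
$$\sum_i\varepsilon_iy_i=0,\qquad y_i\ne y_j\ \text{ for } i\ne j. \tag{7}$$

**Step 2: if $i\ne j$ and $\varepsilon_i=\varepsilon_j$, then $x_i,x_j$ are algebraically independent over $\mathbb K$.** Suppose $P\in\mathfrak p\cap\mathbb K[X_i,X_j]$ has degree at most $D$. The projection to $(n_i,n_j)$ is injective on $\Sigma_N$, because no two relations share a pair. So for most $N$ the image of $Z_N$ has more than $2DRN$ points. It therefore contains $D+1$ points on each of $D+1$ vertical lines.

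Choose such points for each of these $N$. Distinct integers differ by at least $1$, so we obtain $D+1$ distinct zeros of $P$ on each of $D+1$ distinct vertical lines in $\mathbb K^2$. Hence $P=0$.

**Step 3: every $\mathbb K$-derivation $\partial$ of $\mathbb K(x)=\mathbb K(x_1,\dots,x_r)$ extends to $\mathbb L$ with**
$$
\partial\ell_i=\partial x_i/x_i,\qquad\partial u_i=c\,u_i\,\partial\ell_i/\ell_i,\qquad\partial y_i=y_i\,\partial u_i. \tag{8}
$$

Let $d$ be the transcendence degree of $\mathbb K(x)$ over $\mathbb K$. By Step 2, $d\ge2$. Let $V\subset\mathbb L^r$ be the span of the images of the gradients $(D_iP)_{i\le r}$ with $P\in\mathfrak p$. Let $V_0\subset V$ be the span of those with $P\in\mathfrak p\cap\mathbb K[X_1,\dots,X_r]$. In characteristic zero, $\dim V_0=r-d$. We claim that $V=V_0$.

If not, there are $P^1,\dots,P^e\in\mathfrak p$, with $e=r-d+1$, whose gradient matrix has an $e\times e$ minor $\Delta\notin\mathfrak p$. Order $Z_N$ by the size of $|\Delta_N|$. The lower half is large, so by (6) the maximum of $|\Delta_N|$ on it is not negligible. Thus for some $A$ we have $|\Delta_N|\ge N^{-A}$ on the upper half $Z'_N$, for most $N$.

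On $Z'_N$ the functions $P_N^1,\dots,P_N^e$ are uniformly negligible. Their Jacobian matrix in the $e$ chosen variables has inverse bounded by $N^{O(1)}$ there. Their first and second derivatives are bounded by $N^{O(1)}$ on $\Omega_N$. By the quantitative inverse function theorem, the points of $Z'_N$ lie within a uniformly negligible distance of
$$\Gamma_N=\{\xi\in\Omega_N:P_N^1(\xi)=\dots=P_N^e(\xi)=0,\ \Delta_N(\xi)\ne0\}.$$
Here we take $\Delta_N$ to be the actual Jacobian minor. The sets $\Gamma_N$ are manifolds of dimension $d-1$. They belong to one family definable in $\mathbb R_{\exp}$, whose parameters are $N$ and the coefficients of the $P^l_N$.

Choose $d$ algebraically independent elements among the $x_i$. Project onto the corresponding coordinates and divide by $M=2RN$. By Lemma 13, for any $\varepsilon>0$ the projection of $Z'_N$ lies on $O(N^\varepsilon)$ hypersurfaces of bounded degree, for most $N$.

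For small $\varepsilon$, we can therefore choose one hypersurface for each $N$ so that together they contain the projection of a large $Z''\subset Z'$. Normalize their equations, in the original coordinates, to have largest coefficient of modulus $1$. They define a nonzero polynomial over $\mathbb K$ in the chosen $X_i$. By (6) it lies in $\mathfrak p$, contradicting algebraic independence. So $V=V_0$.

The vector $(\partial x_i)$ annihilates $V_0$, and hence $V$. So $P\mapsto\sum_i(\partial x_i)\,(D_iP\bmod\mathfrak p)$ is a derivation $\mathcal R\to\mathbb L$ that vanishes on $\mathfrak p$. It induces the required extension.

**Step 4: two terms of equal sign are proportional.** Let $k\subset\mathbb L$ be the common field of constants of all these extensions. Put $\mathbb F=k(x,\ell,u)$. Each extension $\partial$ preserves $\mathbb F$, and $\partial y_i/y_i\in\mathbb F$. Call $i$ and $j$ equivalent if $y_i/y_j\in\mathbb F$.

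Representatives $y_l$ of distinct classes are linearly independent over $\mathbb F$. To see this, take a shortest relation $\sum t_l=0$ with $t_l\in\mathbb F^\times y_l$. It has at least two terms. Differentiate it and eliminate one term. By minimality, all the $\partial t_l/t_l$ are equal, for every $\partial$. So the ratios of the $t_l$ lie in $k$, which is a contradiction.

It follows that the sum in (7) vanishes over each class separately. By (7), no class is a single index or two indices of opposite signs. So there are $i\ne j$ with
$$\varepsilon_i=\varepsilon_j,\qquad y_i/y_j\in\mathbb F.$$

**Step 5: contradiction with Ax's theorem.** By Step 2, we can extend $x_i,x_j$ to a transcendence basis of $\mathbb K(x)$ over $\mathbb K$. Let $\partial x_i=x_i$, let $\partial$ kill the other basis elements, and extend $\partial$ to $\mathbb L$ by Step 3. By (8), $\partial\ell_i=1$ and $\partial y_j=0$.

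Adjoin indeterminates $z_1,\dots,z_r$ with $\partial z_l=\partial\ell_l/\ell_l$. Let $k'\supset k$ be the field of constants of $\mathbb L(z)$, and put $\mathbb F_0=k'(x)$. This field is preserved by $\partial$ and has transcendence degree $1$ over $k'$. Since $y_j\in k'$, we have $y_i\in\mathbb F_0(\ell,u)$.

List the following pairs $(\alpha,\beta)$, each of which satisfies $\partial\alpha=\partial\beta/\beta$:

- first all $(\ell_l,x_l)$, beginning with $l=i$;
- then all $(z_l,\ell_l)$;
- then all $(cz_l,u_l)$.

Retain a pair if its first entry is $\mathbb Q$-linearly independent, modulo $k'$, of the earlier first entries. Let $m$ be the number of retained pairs. The first pair is retained, because $\partial\ell_i=1$.

Both entries of a discarded pair are algebraic over the field generated by $k'$ and the earlier pairs. Every pair has one entry in the field generated by $\mathbb F_0$ and the earlier pairs. So $\mathbb F_0(\ell,z,u)$ has transcendence degree at most $m+1$ over $k'$.

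By Ax's theorem equality holds, so each retained pair raises the transcendence degree over $\mathbb F_0$ by one. In particular,
$$\text{the retained }\ell_l\text{ and }z_l\text{ are algebraically independent over }\mathbb F_0. \tag{9}$$

The pair $(u_i,y_i)$ also satisfies $\partial u_i=\partial y_i/y_i$ and lies in $\mathbb F_0(\ell,z,u)$. By Ax's theorem again, $u_i$ must be a rational combination of the listed first entries, modulo $k'$. Since $c\in k'$, we can write
$$u_i=\gamma_0+\sum\gamma_l\ell_l+\sum\gamma'_lz_l,$$
with coefficients in $k'$ and with sums over the retained $\ell_l$ and $z_l$.

Differentiating gives $cu_i/\ell_i\in\mathbb F_0(\ell)$, so $u_i\in\mathbb F_0(\ell)$. By (9), every $\gamma'_l$ is zero. The differentiated identity now shows that the nonzero element $cu_i/\ell_i$ lies in $\mathbb F_0$. So does its logarithmic derivative, which is $(c-1)/\ell_i$. Since $c\ne1$, we get $\ell_i\in\mathbb F_0$, contradicting (9).

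This proves Proposition 12 and completes the proof of Theorem 2. ∎
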